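\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amssymb,bm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\U{\mathcal{U}_k}
\newcommand\Ui{\mathcal{U}_k^{\mathrm{ind}}}
\newcommand\A{\mathcal{A}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Bin}{Bin}

\title{The Threshold for Large Trees in a Configuration Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a sparse random graph on $N$ vertices with prescribed degrees contains all trees of maximum degree $k$ with $\varepsilon N$ vertices, for some $\varepsilon>0$. The threshold is that of the $k$-core, and above it the trees are found as induced subgraphs. For $k=2$ this is the existence of a macroscopic path in the giant component. For $k\geq 3$ we also describe the critical window. It has width $1/\log^2N$ and lies on the side where the $k$-core is empty. Inside it, all trees are present up to a size $N^{\alpha+o(1)}$, and we compute the optimal exponent $\alpha$. The proofs rest on a deterministic embedding algorithm which works in graphs whose degrees barely exceed those of the tree.
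\end{abstract}

\section{Introduction}

The configuration model goes back to Bender and Canfield \cite{BC} and to Bollob\'as \cite{Bo}, and is the standard way to sample a graph on $N$ vertices with given degrees. Molloy and Reed \cite{MR} located the point where it acquires a giant component. At the same point it acquires a path of macroscopic length. For the Erd\H{o}s--R\'enyi graph $G(N,c/N)$ with $c>1$, this is a theorem of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, and the path can be taken induced \cite{Su}. For general degrees, Enriquez, Faraud, M\'enard and Noiry \cite{EFMN} obtained such a path from the limiting profile of the Depth First Search. They treated induced paths in \cite{EFMN2}.

Paths are the trees of maximum degree $2$. For trees of maximum degree $k\geq3$, the known results require a large average degree. Fernandez de la Vega \cite{FV} showed that $G(N,c/N)$ contains any given such tree of small linear size when $c$ is a large multiple of $k$. The theorem of Friedman and Pippenger \cite{FP} on expanders gives all these trees simultaneously, and Alon, Krivelevich and Sudakov \cite{AlKS} reached almost spanning trees for large $c$. Induced copies of linear size were obtained only recently, by Gir\~ao and Hurley \cite{GH}, through a theorem on graphs of minimum degree $10^7k$. We are not aware of any $k\geq 3$ for which the threshold was known, in either the ordinary or the induced problem.

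\bigskip

In this article we find this threshold for every $k$ and for general degree distributions. Theorem \ref{th:threshold} shows that it is the same in the two problems, and that it coincides with the threshold for the $k$-core, found by Pittel, Spencer and Wormald \cite{PSW} for $G(N,c/N)$. For instance, with $c_3=3.3509\ldots$, the graph $G(N,c/N)$ contains all trees of maximum degree $3$ on $\varepsilon N$ vertices as induced subgraphs if $c>c_3$, and it misses one on $N^{o(1)}$ vertices if $c<c_3$.

At a finer scale the two transitions separate: for $k\geq3$, large trees appear before the core. Theorem \ref{th:profile} describes a window of width $1/\log^2N$ in which the core is empty, and in which the size up to which all trees are present runs through every power of $N$. We compute the exponent throughout the window.

The $k$-core threshold is a natural candidate, because it is the point where the local limit of the graph starts to contain an infinite $(k-1)$-ary tree \cite{PSW,Ri}. The difficulty is that there is almost no room. A Depth First Search can backtrack out of a dead end at little cost, whereas a branching tree must continue from all of its vertices. Many vertices of the core have degree exactly $k$, and there the embedding has no choice at all. The hypothesis of \cite{FP} forces minimum degree at least $k+1$, so it cannot hold in any subgraph before the $(k+1)$-core appears.

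Our algorithm maintains an explored region, slightly larger than the embedded tree, which grows only by pendant vertices and by long paths attached at both ends. Two branches of the tree can collide only along such a path, and each of them leaves the path at the first vertex that has a spare edge. What must be checked in the random graph is that the paths without such a vertex do not form dense subgraphs. This is a first moment computation, and it remains valid when the core is replaced by the successive stages of a peeling process.

Several ingredients come from earlier work. Reserving edges before they are needed is the pre-emptive strategy of \cite{ABC,GH}. Enlarging a set by minimizing a linear combination of its size and its number of edges is a device from the model theory of sparse graphs \cite{SS,Hr}. We analyse peeling with the method of Janson and Luczak \cite{JL}. The subcriticality of the vertices of degree $k$ in the core was observed in \cite{GDM}, and the slowing down of parallel peeling near the threshold was studied in \cite{JMT,Gao}.

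We do not determine the best constant $\varepsilon$, and for $k=2$ we do not improve on the lengths found in \cite{EFMN,EFMN2}. After stating the results, we work them out for Poisson, regular, geometric and heavy tailed degrees.

\section{Definitions and main results}

\subsection{Trees and cores}

Graphs are finite and may have loops and multiple edges. We write $v(F)$ and $e(F)$ for the numbers of vertices and edges of $F$, and $\ex(F)=e(F)-v(F)$ for its excess. If $X$ is a set of vertices of $G$, then $G[X]$ is the subgraph induced by $X$ and $e(X)=e(G[X])$. We denote by $\deg(x,X)$ the number of half-edges at $x$ that lead to $X$.

Fix $k\geq2$. The \emph{$k$-core} of $G$ is its largest subgraph of minimum degree at least $k$.

\begin{definition}
Let $\U(G)$ be the largest $m$ such that every tree with at most $m$ vertices and maximum degree at most $k$ is isomorphic to a subgraph of $G$. Define $\Ui(G)\leq\U(G)$ in the same way with induced subgraphs.
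\end{definition}

Thus $\mathcal U_2(G)$ is the number of vertices of a longest path.

\subsection{The configuration model}

For each $N$, let $\mathbf d^{(N)}=(d_1,\ldots,d_N)$ be nonnegative integers with even sum $M$. Give $d_x$ half-edges to the vertex $x$ and pair all half-edges uniformly at random. The resulting graph is denoted by $\mathscr C_N$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$.

Let $\bm\pi$ be a probability distribution on $\mathbb Z_+$ with mean $\bar d\in(0,\infty)$. We always assume
\begin{equation}\tag{\textbf{A1}}\label{A1}
\frac1N\#\{x:d_x=i\}\longrightarrow\bm\pi_i\quad\text{for all }i\geq0,\qquad \frac MN\longrightarrow\bar d,
\end{equation}
and we sometimes assume
\begin{equation}\tag{\textbf{A2}}\label{A2}
\frac1N\sum_xd_x^2\longrightarrow\sum_ii^2\bm\pi_i<\infty .
\end{equation}
For $p\in[0,1]$, set
\[
\Phi(p)=\sum_{i\geq1}\frac{i\bm\pi_i}{\bar d}\,\PP\big(\Bin(i-1,p)\geq k-1\big),
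\]
and let $\Phi_N$ be the same function for the empirical distribution of $\mathbf d^{(N)}$. The sign of $\Phi(p)-p$ governs the existence of a macroscopic $k$-core \cite{JL}. For $k=2$, the inequality $\Phi(p)>p$ holds for some $p$ if and only if $\sum_ii(i-1)\bm\pi_i>\bar d$, which is the supercriticality condition of \cite{MR,EFMN}.

\subsection{Main results}

Our first result locates the threshold.

\begin{theorem}\label{th:threshold}
Assume \eqref{A1}.
\begin{enumerate}[(i)]
\item Let $k\geq2$. If $\Phi(p)>p$ for some $p$, there is $\varepsilon>0$ such that w.h.p.
\[\Ui(\mathscr C_N)\geq\varepsilon N.\]
\item Let $k\geq3$ and assume \eqref{A2}. If $\Phi(p)<p$ for all $p\in(0,1]$, then $\log\U(\mathscr C_N)/\log N\to0$ in probability.
\end{enumerate}
\end{theorem}

The second describes the passage from one regime to the other.

\begin{theorem}\label{th:profile}
Let $k\geq3$ and assume \eqref{A1} and \eqref{A2}. Suppose that $\Phi(p)\leq p$ on $(0,1]$, with equality at a single point $p_*<1$, and that $a:=-\Phi''(p_*)/2$ is positive. Suppose also that
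\[
(\log N)^2\min_{p_*/2\leq p\leq1}\big(p-\Phi_N(p)\big)\longrightarrow\theta\in\mathbb R,
\]
and set $\theta_*=\pi^2\log^2(k-1)/a$.
\begin{enumerate}[(i)]
\item If $\theta<\theta_*$, then w.h.p. $\Ui(\mathscr C_N)\geq N/(\log N)^C$, where $C$ is an absolute constant.
\item If $\theta\geq\theta_*$, then in probability
\[
\lim_{N\to\infty}\frac{\log\U(\mathscr C_N)}{\log N}=\lim_{N\to\infty}\frac{\log\Ui(\mathscr C_N)}{\log N}=\sqrt{\frac{\theta_*}{\theta}}.
\]
\end{enumerate}
For every $\theta>0$, the $k$-core of $\mathscr C_N$ is w.h.p. empty.
\end{theorem}

\begin{remark}\label{rem:simple}
Under \eqref{A2}, the probability that $\mathscr C_N$ is simple has a positive lower limit \cite{Ja}. Both theorems then hold for the uniform simple graph with degrees $\mathbf d^{(N)}$.
\end{remark}

\begin{remark}
We do not know whether the logarithmic factor in Theorem \ref{th:profile}(i) can be removed.
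\end{remark}

The algorithm also yields a deterministic statement.

\begin{theorem}\label{th:det}
Let $k\geq3$, $\ell\geq1$ and $m\geq2$. Let $G$ be a nonempty graph of minimum degree at least $k$, with no path made of $\ell$ vertices of degree exactly $k$. If every nonempty subgraph $F$ with $v(F)\leq32\ell m$ satisfies
\[e(F)<\Big(1+\frac1{32\ell}\Big)v(F),\]
then $\Ui(G)\geq m$.
\end{theorem}

\begin{remark}
For $\ell=1$, the hypotheses are minimum degree at least $k+1$, and average degree less than $33/16$ on sets of at most $32m$ vertices. The theorem of \cite{GH} allows the larger average degree $12/5$, but on sets of up to $(10^7k+1)m$ vertices, and it requires minimum degree $10^7k$ and a bound on the maximum degree.
\end{remark}

\section{Examples}

\subsection{Poisson distribution}

Let $k\geq3$ and $\psi(\mu)=\PP(\mathrm{Poisson}(\mu)\geq k-1)$. The threshold for the $k$-core of $G(N,c/N)$ is $c_k=\min_{\mu>0}\mu/\psi(\mu)$. The minimum is attained at a single point $\mu_k$, because $\psi(\mu)/(\mu\psi'(\mu))$ is strictly increasing. We have $c_k\psi'(\mu_k)=1$, and $\mu_k>k-2$ since $\psi$ is strictly convex on $[0,k-2]$. Set
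\[
\lambda_k=\frac{2\pi^2c_k\log^2(k-1)}{\mu_k-k+2}.
\]
For example $c_3\approx3.351$ and $\lambda_3\approx40.06$.

\begin{corollary}
Let $k\geq3$ and $G=G(N,c/N)$.
\begin{enumerate}[(i)]
\item If $c>c_k$ is fixed, then w.h.p. $\Ui(G)\geq\varepsilon N$ for some $\varepsilon=\varepsilon(c,k)>0$.
\item If $c<c_k$ is fixed, then w.h.p. $\U(G)=N^{o(1)}$.
\item If $c=c_k-\lambda/\log^2N$ with $\lambda>0$ fixed, then w.h.p. both $\U(G)$ and $\Ui(G)$ are equal to $N^{\min(1,\sqrt{\lambda_k/\lambda})+o(1)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Given its degrees, $G$ is a uniform simple graph, so Remark \ref{rem:simple} applies. W.h.p. the maximum degree is at most $\log N$ and, uniformly in $i$, there are $Ne^{-c}c^i/i!+O(N^{2/3})$ vertices of degree $i$. This gives \eqref{A1}, \eqref{A2} and $\Phi_N(p)=\psi(cp)+O(N^{-1/4})$, whence (i) and (ii). In case (iii) we have $p_*=\mu_k/c_k$. Since $\psi''(\mu)=\psi'(\mu)(k-2-\mu)/\mu$,
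\[
a=\frac{c_k(\mu_k-k+2)}{2\mu_k},\qquad\theta=\lambda p_*\psi'(\mu_k)=\frac{\lambda\mu_k}{c_k^2},
\]
so that $\theta_*/\theta=\lambda_k/\lambda$.
\end{proof}

\subsection{Regular graphs}

If all degrees equal $d\geq k+1$, then $\Phi(p)=1-O((1-p)^2)$ near $1$. Hence a random $d$-regular graph contains all trees of maximum degree $d-1$ on $\varepsilon N$ vertices as induced subgraphs.

This fails for $d=k\geq3$. A complete $(k-1)$-ary tree of given height is then determined by its root and by the unused half-edge there. When $i$ of its edges have been revealed, the next one closes a cycle with probability at least $i/(kN)$. A union bound over the $kN$ starting points gives $\U(\mathscr C_N)=O(\sqrt{N\log N})$ w.h.p.

\subsection{Geometric distribution}

Let $\bm\pi$ be geometric on $\mathbb Z_+$ with mean $\bar d$. With $z=\bar dp/(1+\bar dp)$ one finds $\Phi(p)=z^{k-1}(k-(k-1)z)$. The critical mean is therefore
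\[
\Big(\max_{0\leq z\leq1}z^{k-2}(1-z)\big(k-(k-1)z\big)\Big)^{-1}.
\]
It equals $1/2$ for paths, in agreement with \cite{EFMN}, and $54/(10+7\sqrt7)\approx1.893$ for $k=3$.

\subsection{Heavy tailed distribution}

Suppose that $\sum_{j\geq i}\bm\pi_j$ is of order $i^{-\gamma}$, with $1<\gamma<2$. The terms with $i\geq 2k/p$ show that $\Phi(p)$ is at least of order $p^{\gamma-1}$ as $p\to0$. Theorem \ref{th:threshold}(i), which needs no second moment, then applies to $\mathscr C_N$ for every $k$.

\section{Embedding while exploring}\label{sec:algo}

This section is deterministic. We fix $k\geq2$ and a graph $G$.

\subsection{Layers and forced paths}

\begin{definition}
A \emph{layering} of depth $J\geq1$ is a sequence $V_0\supseteq V_1\supseteq\cdots\supseteq V_J$ of sets of vertices such that
\begin{equation}\label{eq:layer}
\deg(x,V_{j-1})\geq k\quad\text{and}\quad\deg(x,V_j)\geq k-1\qquad(1\leq j\leq J,\ x\in V_j).
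\end{equation}
\end{definition}

Fix a layering and let $H=G[V_0]$. From now on, a \emph{path} $x_0x_1\ldots x_l$ of $H$ is a walk with $l\geq1$ distinct edges whose \emph{inner} vertices $x_1,\ldots,x_{l-1}$ are distinct from each other and from the two ends. The ends may coincide. For an inner vertex $x$, let $o(x,j)$ be the number of half-edges at $x$ that lead to $V_j$ and are not used by the path. We say that $x$ is
\begin{itemize}
\item of \emph{type A} if $x\in V_j$ and $o(x,j-1)=k-2$ for some $j\geq1$;
\item of \emph{type B} if $x\in V_j$ and $o(x,j)=k-3$ for some $j\geq1$.
\end{itemize}

\begin{definition}
A path is \emph{forced} if each inner vertex is of type A or B, and all but at most $J$ of them are of type B. A \emph{net} of size $R\geq1$ is a family of $R$ edge-disjoint forced paths, such that no inner vertex of one of them lies on another. It is \emph{dense} if its union has excess at least $R/32$.
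\end{definition}

Single edges are forced, and so are subpaths of forced paths. The excess of a net is $R$ minus the number of vertices that are ends of its paths.

The main example is the \emph{constant} layering, of any depth, in which all $V_j$ are equal and $H$ has minimum degree at least $k$. Type B does not occur there, and the inner vertices of a forced path have degree exactly $k$ in $H$. General layerings are needed only for Theorem \ref{th:profile}.

\begin{proposition}\label{prop:embed}
Let $m\geq2$, and suppose that $J\geq m$ or $(k-1)^J>m$. If $e(V_J)>|V_J|$ and there is no dense net of size at most $32m$, then $\Ui(G)\geq m$.
\end{proposition}

We work under these hypotheses until the end of the section.

\subsection{Closed subgraphs}

For a connected subgraph $F$ of $H$, let $\kappa(F)$ be the least size of a net with union $F$, with $\kappa(F)=0$ if $F$ has no edge. Define
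\[
\delta(F)=\frac{\kappa(F)}{16}-\ex(F).
\]
To add an edge to a net, it suffices to cut the paths passing through its ends. Hence adding a pendant edge to $F$ increases $\delta$ by at most $1/8$. Adding an edge between vertices of $F$ increases $\kappa$ by at most $3$ and $\ex$ by $1$, so it decreases $\delta$.

Call $F$ \emph{small} if it is connected and $\ex(F)\leq m$. A connected subgraph of a small graph is small. Every small $F$ satisfies $\ex(F)<\kappa(F)/32$: this is our hypothesis when $1\leq\kappa(F)\leq32m$, and it is immediate otherwise. Equivalently,
\begin{equation}\label{eq:small}
\ex(F)<\delta(F)\qquad\text{for every small }F.
\end{equation}
A small $F$ is \emph{closed} if $\delta(F')\geq\delta(F)$ for all small $F'\supseteq F$. A \emph{closure} of a small $F$ is a minimizer of $\delta$ among the small subgraphs containing $F$. It is closed. Moreover,
\begin{equation}\label{eq:induced}
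\text{a closed $F$ with $\delta(F)\leq m$ is an induced subgraph of $H$.}
\end{equation}
Indeed, \eqref{eq:small} gives $\ex(F)\leq m-1$, so adding a missing edge would keep $F$ small and decrease $\delta$.

Call a path \emph{loose} if it is not a concatenation of at most three forced paths.

\begin{lemma}\label{lem:reduce}
Suppose that $H[S]$ is closed, that $H[S']$ is small, and that $S\subsetneq X\subseteq S'$. Then $H[X]$ has one of the following:
\begin{enumerate}
\item a connected component disjoint from $S$;
\item a vertex of degree $1$ outside $S$;
\item a loose path whose inner vertices lie outside $S$ and have degree $2$ in $H[X]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. Then $H[X]$ is connected, hence small, and the vertices of $X\setminus S$ have degree at least $2$ in it. Let $z$ of them have degree at least $3$. The edges of $H[X]$ outside $H[S]$ split into $r\geq1$ paths, whose inner vertices are exactly the vertices of $X\setminus S$ of degree $2$. Counting ends gives $3z\leq2r$, so
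\[
\ex(H[X])-\ex(H[S])=r-z\geq r/3 .
\]
None of these $r$ paths is loose. Cut each of them into at most three forced paths, and cut an optimal net for $H[S]$ at their ends. This shows that $\kappa(H[X])\leq\kappa(H[S])+5r$. Therefore $\delta(H[X])-\delta(H[S])\leq5r/16-r/3<0$, although $H[S]$ is closed.
\end{proof}

\subsection{The algorithm}

Let $T$ be a tree with at most $m$ vertices and maximum degree at most $k$. Root it at a leaf, so that each vertex has at most $k-1$ children. Whenever a vertex has exactly $k-1$ children, choose one with the fewest descendants and call it \emph{light}. All other children are \emph{ordinary}. Each vertex thus has at most $k-2$ ordinary children.

The root receives the \emph{level} $J$. An ordinary child has the level of its parent, and a light child has this level minus one. A vertex of level $J-i$ has depth at least $i$, and its subtree has at most $m(k-1)^{-i}$ vertices. By the hypothesis on $J$, all levels $\lev(u)$ are at least $1$.

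Let $T'$ be a subtree of $T$ which is empty or contains the root. A vertex outside $T'$ is \emph{pending} if it is the root or if its parent is in $T'$. A \emph{state} on a set $X\subseteq V_0$ consists of the following objects.
\begin{itemize}
\item A subtree $T'$ as above, and an isomorphism $\varphi$ from $T'$ onto an induced subgraph of $H[X]$, with $\varphi(u)\in V_{\lev(u)}$ for all $u\in T'$.
\item For each pending vertex $u$, a \emph{reserved} edge from $X$ to $V_{\lev(u)}\setminus X$. These edges are distinct. If $u$ has a parent, its edge starts at the image of this parent.
\end{itemize}
Two reserved edges may have the same end outside $X$. A state \emph{extends} another if its embedding extends the former one, and if the vertices which remain pending keep their reserved edges.

\begin{lemma}\label{lem:extend}
Suppose that $H[S]$ is closed, that $H[S']$ is small, and that $S\subseteq X\subseteq S'$. Then every state on $S$ extends to a state on $X$.
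\end{lemma}

\begin{proof}
We use induction on $|X|$, the case $X=S$ being trivial. Apply Lemma \ref{lem:reduce}, and let $X'$ be obtained from $X$ by removing the component, the vertex, or the inner vertices of the path that it provides. By induction the state extends to $X'$. There are three cases.

\smallskip
\noindent\textbf{1. A component.} No edge joins it to $X'$, so the state on $X'$ is also a state on $X$.

\smallskip
\noindent\textbf{2. A vertex $x$ of degree $1$.} If its edge is not reserved, nothing changes. If the edge is reserved for a vertex $u$ of level $j$, set $\varphi(u)=x$. The other half-edges at $x$ leave $X$. By \eqref{eq:layer}, at least $k-2$ of them lead to $V_j$ and at least $k-1$ lead to $V_{j-1}$. We can therefore reserve edges for the ordinary children of $u$, and then for its light child if it has one.

\smallskip
\noindent\textbf{3. A loose path $x_0\ldots x_l$.} Let $i$ be the largest index such that $x_0\ldots x_i$ is forced, and $i'$ the smallest such that $x_{i'}\ldots x_l$ is forced. As the path is loose,
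\[1\leq i,\qquad i+2\leq i'\leq l-1.\]
The only edges between $X'$ and $X\setminus X'$ are the first and last edges of the path. If the first is reserved, we embed its pending vertex at $x_1$ and proceed as follows.

Suppose that a vertex $u$ of level $j$ has just been embedded at $x=x_s\in V_j$. The half-edges at $x$ which are off the path leave $X$. By \eqref{eq:layer} we have $o(x,j)\geq k-3$ and $o(x,j-1)\geq k-2$.
\begin{itemize}
\item If $o(x,j)\geq k-2$ and $o(x,j-1)\geq k-1$, we reserve edges off the path for all children of $u$.
\item If $o(x,j)=o(x,j-1)=k-2$, then $x$ is of type A, and \eqref{eq:layer} gives $x_{s+1}\in V_{j-1}$. We reserve edges off the path for the ordinary children. The light child, if any, is embedded at $x_{s+1}$.
\item If $o(x,j)=k-3$, then $x$ is of type B, and \eqref{eq:layer} gives $x_{s+1}\in V_j$. We reserve edges off the path for up to $k-3$ ordinary children, and then for the light child. If an ordinary child remains, it is embedded at $x_{s+1}$.
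\end{itemize}
We continue as long as a child is embedded on the path. A move of the second kind lowers the level, so there are at most $J$ such moves. Consequently the procedure moves to $x_{s+1}$ only if $x_0\ldots x_{s+1}$ is forced, and it stops at $x_i$ at the latest.

If the last edge is reserved, we do the same from the other end, and use only vertices $x_s$ with $s\geq i'$. Since $i'\geq i+2$, the two occupied segments are disjoint and not adjacent. The embedding is thus still induced, and all reserved edges leave $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
Since $e(V_J)>|V_J|$, some component $\mathcal K$ of $H[V_J]$ has excess at least $1$. Let $F_0$ be a closure of a single vertex of $\mathcal K$. Then $\delta(F_0)\leq1$, so $F_0$ is induced by \eqref{eq:induced}, and $\ex(F_0)\leq0$ by \eqref{eq:small}. Hence $F_0$ does not contain all vertices of $\mathcal K$, and some edge of $\mathcal K$ leaves $F_0$. Reserving it for the root defines a state on the vertex set of $F_0$, with $T'$ empty.

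Suppose that $F_n$ is closed and induced, that $\delta(F_n)\leq1+n/8$, and that its vertex set carries a state with $v(T')\geq n$. If $T'=T$, we are done. Otherwise $n<m$ and some vertex $u$ is pending. Add its reserved edge to $F_n$ as a pendant edge, which keeps the graph small, and let $F_{n+1}$ be a closure of the result. Then
\[\delta(F_{n+1})\leq1+(n+1)/8\leq m,\]
so $F_{n+1}$ is induced. By Lemma \ref{lem:extend} the state extends to its vertex set. The edge reserved for $u$ lies in $F_{n+1}$, so $u$ is now embedded. After at most $m$ steps, $T$ is embedded as an induced subgraph of $H$, hence of $G$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{th:det}}

Use the constant layering of depth $m$ with $H=G$. As $k\geq3$, there are more edges than vertices. Forced paths have at most $\ell$ edges. The union $F$ of a dense net of size $R\leq32m$ would therefore satisfy $v(F)\leq\ell R\leq32\ell m$ and $\ex(F)\geq v(F)/(32\ell)$, which is excluded. Proposition \ref{prop:embed} applies. \qed

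\subsection{Peeling a configuration model}\label{sec:tools}

We collect here the tools for the random case. Their proofs are given in Section \ref{sec:tech}.

A \emph{deletion scheme} selects and deletes vertices one at a time, each choice depending only on the edges incident to the vertices already deleted. We build the graph along with the scheme, by a variant of the construction in \cite{JL}. Give the half-edges independent uniform labels in $(0,1)$. While the selected vertex has an unpaired half-edge, take the first one in a fixed order, and pair it with the half-edge of largest label among the other unpaired ones. When the scheme stops, finish the pairing by deleting the remaining vertices in a fixed order.

Let $\tau_0=1$, and let $\tau_i$ be the label of the partner in the $i$-th pairing. The current value $\tau$ of this decreasing sequence is the \emph{clock}. Let $d_x(p)$ be the number of half-edges at $x$ with label less than $p$.

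\begin{lemma}\label{lem:clock}
\begin{enumerate}[(a)]
\item At every stage, given the pairs already formed, the rest of the pairing is uniform. A vertex $x$ which has not been selected has exactly $d_x(\tau)$ unpaired half-edges.
\item For $u>0$, we have $\PP\big(\max_i|\tau_i^2-(1-2i/M)|>u\big)\leq4e^{-(M-2)u^2}$.
\item For every $\beta>0$ there is $K_\beta$ such that, with probability at least $1-\beta$, we have $\tau_i^2\leq K_\beta(1-2i/M)$ for all $i<M/2$.
\item Let $\A$ be a deterministic set of vertices of degree at most $\Delta\leq\log^3N$. W.h.p., for all $p,p'\in[0,1]$ and all $f:\{0,\ldots,\Delta\}^2\to[0,\Delta]$, the sum $\sum_{x\in\A}f(d_x(p),d_x(p'))$ is within $N^{3/4}$ of its expectation.
\end{enumerate}
\end{lemma}

Once $\A$ is chosen, we denote by $\mathbf G$ the event that the conclusion of (d) holds and that the maximum in (b) is at most $N^{-1/4}$. It holds w.h.p. On $\mathbf G$, the number of unpaired half-edges is always $M\tau^2+O(N^{3/4})$, and each pairing changes $\tau^2$ by $O(N^{-1/4})$. Set
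\[
\Psi(p)=\frac1M\sum_{x\in\A}d_x\,\PP\big(\Bin(d_x-1,p)\geq k-1\big).
\]
Summing over half-edges gives, for $p'\leq p$,
\begin{equation}\label{eq:mean}
\E\sum_{x\in\A}d_x(p')\mathbf 1_{\{d_x(p)\geq k\}}=Mp'\,\Psi(p).
\end{equation}
Differentiating $\Psi$ gives
\begin{equation}\label{eq:deriv}
\begin{split}
M\Psi'(p)&=\sum_{x\in\A}d_x(d_x-1)\,\PP\big(\Bin(d_x-2,p)=k-2\big)\\
&=\frac{k(k-1)}{p^2}\sum_{x\in\A}\PP\big(d_x(p)=k\big).
\end{split}
\end{equation}

Dense nets will be excluded by a union bound. A \emph{frame} of size $R$ is a set of $R$ disjoint pairs of half-edges. The frame of a net consists of the pairs formed by the first and last half-edges of its paths.

\begin{lemma}\label{lem:count}
Consider a random pairing of the half-edges of $N$ vertices, and a layering in which all vertices of $V_0$ have degree at most $\Delta$. Let $\mathcal E$ be an event, let $\Lambda\geq1$, and let $1\leq R_0\leq N(18\Delta^2\Lambda)^{-32}$. Suppose that every frame of size $R\leq R_0$ satisfies
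\[
\PP(\mathcal E\text{ holds and some net has this frame})\leq(\Lambda/N)^R.
\]
Then the probability that $\mathcal E$ holds and there is a dense net of size at most $R_0$ is at most $2R_0^{-1/32}$.
\end{lemma}

\subsection{Proof of Theorem \ref{th:threshold}(i)}

We first pass to an induced subgraph with bounded degrees and a nondegenerate core. Let $\Phi^\Delta$ be the sum defining $\Phi$, restricted to $i\leq\Delta$. Choose $\Delta$ so large that the polynomial $Q(p)=\Phi^\Delta(p)/p$ exceeds $1$ somewhere in $(0,1)$. Note that $Q(1)\leq1$. Choose $\xi\in(0,1)$ such that $1/\xi$ is less than $\max_{[0,1]}Q$ and is not a critical value of $Q$. Let $\hat p$ be the largest solution of $\xi Q(p)=1$ in $(0,1)$. Then $Q'(\hat p)<0$. Hence $p-\xi\Phi^\Delta(p)$ is positive on $(\hat p,1]$ and negative just below $\hat p$, and $\xi(\Phi^\Delta)'(\hat p)<1$.

For each $i\leq\Delta$, put in $\A$ a proportion $\xi$ of the vertices of degree $i$, rounding down. Then $\Psi\to\xi\Phi^\Delta$ uniformly, and the derivatives converge too. Delete the vertices outside $\A$, and then delete vertices of current degree less than $k$ as long as possible. What remains is the $k$-core $H$ of $\mathscr C_N[\A]$.

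At any stage of this scheme, a vertex $x\in\A$ with $d_x(\tau)\geq k$ has not been selected. The number of unpaired half-edges is thus at least $\sum_{x\in\A}d_x(\tau)\mathbf 1_{\{d_x(\tau)\geq k\}}$, with equality when the scheme stops. On $\mathbf G$, by \eqref{eq:mean},
\[
\tau\big(\tau-\xi\Phi^\Delta(\tau)\big)\geq-o(1)
\]
throughout, and the left-hand side is $o(1)$ at the end. The clock moves by steps $o(1)$, so it cannot go below $\hat p-o(1)$. It therefore stops at $\hat p+o(1)$.

Let $M'$ be the number of half-edges of $H$, and $n_k$ its number of vertices of degree $k$. We have $M'=(\hat p^2+o(1))M$, and $k(k-1)n_k/M'\to\xi(\Phi^\Delta)'(\hat p)$ by \eqref{eq:deriv}. There are therefore constants $\rho<1$ and $\eta>0$ such that w.h.p., for all $R\leq\eta N$,
\begin{equation}\label{eq:corona}
M'-2R-1\geq\eta N\qquad\text{and}\qquad k(k-1)n_k\leq\rho\,(M'-2R-1).
\end{equation}
In particular $H$ has a vertex of degree larger than $k$, so $e(H)>v(H)$.

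Condition on the pairs formed by the scheme, and assume \eqref{eq:corona}. Then $H$ is a uniform pairing of its $M'$ half-edges. We give it the constant layering of depth $N$. Fix a frame of size $R\leq\eta N$. A net with this frame and $n$ inner vertices is specified by the lengths of its paths, by a sequence of $n$ distinct vertices of degree $k$, and by an ordered pair of half-edges at each of them. It consists of $R+n$ edges. The expected number of such nets is thus at most
\[
\binom{n+R-1}{R-1}\frac1{(\eta N)^R}\prod_{i=0}^{n-1}\frac{k(k-1)(n_k-i)}{M'-2R-1-2i}\leq\binom{n+R-1}{R-1}\frac{\rho^n}{(\eta N)^R},
\]
where $n\leq n_k$ and we used $k(k-1)\geq2$. The sum over $n$ is at most $((1-\rho)\eta N)^{-R}$. By Lemma \ref{lem:count}, for some $\varepsilon>0$ there is w.h.p. no dense net of size at most $32\lceil\varepsilon N\rceil$. Proposition \ref{prop:embed} concludes the proof. \qed

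\subsection{Proof of the upper bounds}\label{sec:upper}

From now on $k\geq3$ and \eqref{A2} holds. We set
\[
\omega=\frac1{\log N},\qquad\Delta=\lfloor\omega^{-3}\rfloor,\qquad\A=\{x:d_x\leq\Delta\},\qquad g(p)=p-\Psi(p).
\]
By \eqref{A2}, the vertices outside $\A$ carry $O(N\omega^3)$ half-edges, so $\Psi=\Phi_N+O(\omega^3)$. Each derivative of $p\mapsto\PP(\Bin(i,p)\geq k-1)$ is bounded on compact subsets of $(0,1]$, uniformly in $i$. Hence $\Psi\to\Phi$ on such sets, together with all derivatives.

In the setting of Theorem \ref{th:profile}, let $p_N$ minimize $g$ on $[p_*/2,1]$. Then $p_N\to p_*$, we have $\Psi'(p_N)=1$ for large $N$, and for $y$ in a fixed neighbourhood of $0$,
\begin{equation}\label{eq:taylor}
g(p_N+y)=(\theta+o(1))\,\omega^2+(a+o(1))\,y^2+O(|y|^3).
\end{equation}
Moreover, for each $p_0>0$ there is $b>0$ such that, for large $N$,
\begin{equation}\label{eq:global}
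g(p)\geq g(p_N)+b\,(p-p_N)^2\qquad(p_0\leq p\leq1).
\end{equation}

The upper bounds come from parallel peeling. Let $Z_0$ be the set of all vertices, let $Z_{j+1}=\{x\in Z_j:\deg(x,Z_j)\geq k\}$, and let $h_N=\inf\{j:Z_j=\emptyset\}$. Suppose that $\mathscr C_N$ contains the ball of radius $h$ of the $k$-regular tree. By induction on $j$, the vertices of this ball within distance $h-j$ of its centre are in $Z_j$, so $h<h_N$. The ball has at most $3(k-1)^h$ vertices, and therefore
\[
\U(\mathscr C_N)\leq3(k-1)^{h_N}.
\]
Also, the $k$-core is empty when $h_N$ is finite. Since $\pi\log(k-1)/\sqrt{a\theta}=\sqrt{\theta_*/\theta}$, the next statement implies Theorem \ref{th:threshold}(ii), the upper bound in Theorem \ref{th:profile}(ii), and the last assertion of Theorem \ref{th:profile}.

\begin{proposition}
Let $\sigma_*=0$ in the setting of Theorem \ref{th:threshold}(ii), and $\sigma_*=\pi/\sqrt{a\theta}$ in the setting of Theorem \ref{th:profile} with $\theta>0$. For every $\sigma>\sigma_*$, w.h.p. $h_N\leq\sigma\log N$.
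\end{proposition}

\begin{proof}
Parallel peeling is a deletion scheme. Let $t_j$ be the clock when the remaining set is $Z_j$. By Lemma \ref{lem:clock}(a),
\begin{equation}\label{eq:round}
2e(Z_{j+1})\leq\sum_xd_x(t_{j+1})\mathbf 1_{\{d_x(t_j)\geq k\}}.
\end{equation}

\noindent\textbf{Until the clock reaches a fixed $p_0>0$.} On $\mathbf G$, \eqref{eq:round} and \eqref{eq:mean} give $t_{j+1}^2\leq t_{j+1}\Psi(t_j)+O(\omega^3)$. In both settings, $g$ is at least of order $\omega^2$ on $[p_0,1]$. Hence, as long as $t_{j+1}\geq p_0$,
\[
t_j-t_{j+1}\geq(1-o(1))\,g(t_j).
\]
In the first setting $g$ is bounded away from $0$ on $[p_0,1]$, so there are $O(1)$ such rounds.

In the second setting, fix a small $y_0>0$. There are $O(1)$ such rounds with $|t_j-p_N|>y_0$. Within distance $2y_0$ of $p_N$ we have $g'=O(y_0)$. So for each of the other rounds, $[t_{j+1},t_j]$ contains a subinterval of $[p_N-2y_0,p_N+2y_0]$ on which $1/g$ has integral at least $1-O(y_0)$. By \eqref{eq:taylor}, the number of these rounds is at most
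\[
(1+O(y_0))\int_{\mathbb R}\frac{\mathrm dy}{\theta\omega^2+ay^2}=(1+O(y_0))\,\sigma_*\log N.
\]
In both settings, the clock is thus below $p_0$ after at most $(\sigma_*+o(1))\log N$ rounds.

\smallskip
\noindent\textbf{After the clock reaches $p_0$.} Fix $\beta\in(0,1)$ and consider
\[
Y(p)=\frac1{p^2}\sum_xd_x(p)\big(d_x(p)-1\big)\mathbf 1_{\{d_x(p)\geq3\}}.
\]
As $p$ decreases, $d_x(p)(d_x(p)-1)/p^2$ is a martingale and the indicator can only decrease. So $Y$ is a nonnegative supermartingale. We have $\E Y(p_0)\leq\sum_xd_x^2\min(1,d_xp_0)$, and by \eqref{A1} and \eqref{A2} this is an arbitrarily small multiple of $M$ if $p_0$ is small. By the maximal inequality, we can choose $p_0$ so that, with probability at least $1-\beta$, we have $Y(p)\leq\beta M/K_\beta$ for all $p\leq p_0$.

Suppose that this event and that of Lemma \ref{lem:clock}(c) hold. If $t_j\leq p_0$ and $e(Z_j)\geq1$, then \eqref{eq:round} gives
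\[
2e(Z_{j+1})\leq t_j^2\,Y(t_j)\leq2\beta\,e(Z_j).
\]
Hence, with probability at least $1-2\beta-o(1)$,
\[h_N\leq\Big(\sigma_*+\frac1{\log(1/\beta)}+o(1)\Big)\log N.\]
It remains to let $\beta\to0$.
\end{proof}

\subsection{Proof of the lower bounds in Theorem \ref{th:profile}}\label{sec:lower}

We keep the notation of Section \ref{sec:upper}. Fix $\sigma>0$ with $a\theta\sigma^2<\pi^2$, and let $J=\lceil\sigma\log N\rceil$. We will show that w.h.p.
\begin{equation}\label{eq:goal}
\Ui(\mathscr C_N)\geq\min\Big\{(k-1)^J-1,\ \big\lfloor N\omega^{225}/32\big\rfloor\Big\}.
\end{equation}
If $\theta<\theta_*$, we may take $\sigma>1/\log(k-1)$, which gives (i). If $\theta\geq\theta_*$, letting $\sigma$ increase to $\pi/\sqrt{a\theta}$ gives the lower bound in (ii).

Choose $\theta'>\max(\theta,0)$ with $a\theta'\sigma^2<\pi^2$. Then choose $K\geq1$ so large that
\begin{equation}\label{eq:K}
\int_{-K}^K\frac{\mathrm dy}{\theta'+ay^2}>\sigma\qquad\text{and}\qquad\theta+bK^2>1,
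\end{equation}
where $b$ is given by \eqref{eq:global} with $p_0=p_*/2$. We use the following deletion scheme, always breaking ties by the index of the vertex.
\begin{enumerate}
\item Delete the vertices outside $\A$. Then delete vertices of current degree less than $k$, until there are none or until at most $M(p_N+K\omega)^2$ half-edges remain. The remaining set is $V_0$.
\item For $j=0,\ldots,J-1$, delete all $x\in V_j$ with $\deg(x,V_j)<k$. Then delete vertices of current degree less than $k-1$ as long as possible. The remaining set is $V_{j+1}$.
\end{enumerate}
This defines a layering, which is a function of the pairing alone. Let $t_j$ be the clock when the remaining set is $V_j$, and write $t_j=p_N+\omega y_j$. We work on $\mathbf G$.

Suppose that step 1 stopped with more than $M(p_N+K\omega)^2$ half-edges. The remaining vertices would then be the $x\in\A$ with $d_x(t_0)\geq k$, so $g(t_0)=O(N^{-1/4})$ by \eqref{eq:mean}. As $y_0\geq K-o(1)$, this contradicts \eqref{eq:global} and \eqref{eq:K}. Deleting the vertices outside $\A$ removes $o(N)$ half-edges, and each later deletion removes at most $2\Delta$. Hence $y_0=K+o(1)$.

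Now suppose that $y_j\geq-K$, and consider any stage of the construction of $V_{j+1}$. A vertex $x\in\A$ with $d_x(t_j)\geq k$ and $d_x(\tau)\geq k-1$ has not been selected. If $d_x(p)\geq k$ and $d_x(p')\leq k-2$, then $x$ has two labels in $[p',p)$, which has probability at most $d_x^2(p-p')^2$. By \eqref{eq:mean} and \eqref{A2}, for $p'\leq p$,
\[
\E\sum_{x\in\A}d_x(p')\mathbf 1_{\{d_x(p)\geq k,\ d_x(p')\geq k-1\}}\geq Mp'\Psi(p)-O\big(N(p-p')^2\big).
\]
Comparing with the number of unpaired half-edges, we get
\[\tau^2\geq\tau\Psi(t_j)-O\big((t_j-\tau)^2+N^{-1/4}\big).\]
As long as $t_j-\tau\leq\omega^{3/2}$, this implies
\[
t_j-\tau\leq g(t_j)+O(\omega^3)=O(\omega^2).
\]
The clock moves by steps $O(N^{-1/4})$, so $t_j-\tau$ never reaches $\omega^{3/2}$, and the last bound holds for $\tau=t_{j+1}$. With \eqref{eq:taylor}, for large $N$,
\[
0\leq y_j-y_{j+1}\leq\omega\,(\theta'+ay_j^2),\qquad\text{so}\qquad\int_{y_{j+1}}^{y_j}\frac{\mathrm dy}{\theta'+ay^2}\leq(1+o(1))\,\omega .
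\]
Since $J\omega\to\sigma$, it follows from \eqref{eq:K} that $y_J\geq-K$. Thus the event
\[
\mathcal E=\Big\{M(p_N-2K\omega)^2\leq2e(V_J)\leq2e(V_0)\leq M(p_N+2K\omega)^2\Big\}
\]
holds w.h.p. Furthermore $\mathscr C_N[V_J]$ has minimum degree at least $2$. It contains every $x\in\A$ with $d_x(t_J)\geq k$, and such vertices exist on $\mathbf G$. So $e(V_J)>|V_J|$.

The bound \eqref{eq:goal} now follows from Proposition \ref{prop:embed} and the next lemma, which is proved in Section \ref{sec:window}. \qed

\begin{lemma}\label{lem:window}
The probability that $\mathcal E$ holds and this layering has a dense net of size at most $N\omega^{225}$ tends to $0$.
\end{lemma}

\section{Technical lemmas}\label{sec:tech}

\subsection{The clock}

\begin{proof}[Proof of Lemma \ref{lem:clock}]
Given the pairs formed and the past values of the clock, the labels of the unpaired half-edges are independent and uniform on $(0,\tau)$. This follows by induction, since the half-edge to be paired is chosen without looking at them. Each partner is therefore uniform. A half-edge at a vertex which has not been selected can only be paired as a partner, so it is unpaired if and only if its label is less than $\tau$. This proves (a).

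Let $n=M/2$. The same induction shows that $\tau_i/\tau_{i-1}=U_i^{1/(M-2i+1)}$, with $U_1,\ldots,U_n$ independent and uniform. Hence $Y_i'\leq\tau_i^2\leq Y_i$, where
\[
Y_i=\prod_{r=1}^iU_r^{1/(n-r+1)},\qquad Y_i'=\prod_{r=1}^iU_r^{1/(n-r)}\quad(i<n),\qquad Y_n'=0.
\]
The sequences $(Y_i)_{1\leq i\leq n}$ and $(Y'_i)_{1\leq i<n}$ are distributed as the decreasing order statistics of $n$ and $n-1$ uniform variables. By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Ma}, the empirical distribution function of $r$ uniform variables is uniformly within $u$ of the identity, except with probability $2e^{-2ru^2}$. When this holds for both samples, $Y_i$ and $Y_i'$ are within $u$ of $1-i/n$ for all $i$. This proves (b).

For $K\geq4$, Chernoff's bound shows that the $r$-th smallest of $n$ uniform variables exceeds $Kr/(2n)$ with probability at most $e^{-Kr/16}$. The variable $Y_i$ corresponds to $r=n-i+1$, which is at most $2(n-i)$ for $i<n$. Summing over $r$ gives (c).

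For (d), consider the number of $x\in\A$ with $d_x(p)\geq r$ and $d_x(p')\geq r'$. By Hoeffding's inequality, w.h.p. it is within $N^{2/3}$ of its mean for all $r,r'\leq\Delta$ and all $p,p'$ that are multiples of $1/N$. It is monotone in $p$ and $p'$, and its mean varies by at most $2\Delta$ across a cell of this grid. The deviation is thus $O(N^{2/3})$ for all $p,p'$. The sum in (d) is a combination of $(\Delta+1)^2$ such counts with coefficients $O(\Delta)$, and $\Delta^3N^{2/3}=o(N^{3/4})$.
\end{proof}

\subsection{Counting frames}

\begin{proof}[Proof of Lemma \ref{lem:count}]
The frame of a dense net of size $R$ is carried by at most $31R/32$ vertices, each of degree at most $\Delta$. The number of such frames is at most
\[
\binom N{\lfloor31R/32\rfloor}\frac{(\Delta R)^{2R}}{R!}\leq3^R\Big(\frac NR\Big)^{31R/32}(3\Delta^2R)^R=\Big(9\Delta^2N\Big(\frac RN\Big)^{1/32}\Big)^R.
\]
The probability in question is therefore at most
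\[
\sum_{1\leq R\leq R_0}\Big(9\Delta^2\Lambda\Big(\frac RN\Big)^{1/32}\Big)^R\leq\sum_{1\leq R\leq R_0}2^{-R}\Big(\frac R{R_0}\Big)^{1/32}\leq2R_0^{-1/32}.\qedhere
\]
\end{proof}

\subsection{Forced paths in the critical window}\label{sec:window}

Whether a path is forced depends on the whole graph, through the layering. The point of the next proof is that, once the edges of the path are fixed, it can be tested on independent labels.

\begin{proof}[Proof of Lemma \ref{lem:window}]
Let $L=\lceil\log^2N\rceil$, and fix a frame of size $R\leq N\omega^8$. A \emph{candidate} is a partial pairing $F$ that joins each pair of the frame by a path with at most $L$ inner vertices, all in $\A$ and lying on no other of these paths. Its number $s$ of pairs is at most $R(L+1)=O(N\omega^6)$. As $RL^2=o(N)$, for large $N$ we have
\begin{equation}\label{eq:present}
\PP(F\subseteq\mathscr C_N)\leq(M-2s)^{-s}\leq2^RM^{-s}.
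\end{equation}

\noindent\textbf{Conditioning on a candidate.} Given $F\subseteq\mathscr C_N$, the other $M-2s$ half-edges are paired uniformly. We generate their pairing as in Section \ref{sec:tools}, with labels on these half-edges only, while running the scheme of Section \ref{sec:lower}. This is legitimate because the choices of the scheme depend only on $F$ and on the pairs already formed. Let $d_x'(p)$ count the labels less than $p$ at $x$, and let $t_j$ again be the clock when the remaining set is $V_j$.

At that time there are $2e(V_j)-O(s)$ unpaired labelled half-edges. Apply Lemma \ref{lem:clock}(b) with $u=\omega^2$. Outside an exceptional event of probability at most $e^{-c_0N\omega^4}$, where $c_0>0$ is a constant, the event $\mathcal E$ implies
\begin{equation}\label{eq:inside}
p^-:=p_N-3K\omega\leq t_J\leq t_0\leq p_N+3K\omega=:p^+.
\end{equation}
For an inner vertex $x$ of $F$, define the events
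\[
A_x=\{d'_x(p_N)=k-2\},\qquad B_x=\{d'_x(p^-)\leq k-2\ \text{ and }\ d'_x(p^+)>d'_x(p^-)\}.
\]
They depend only on the $d_x-2$ labels at $x$.

Assume \eqref{eq:inside}. By Lemma \ref{lem:clock}(a), $o(x,j)=d'_x(t_j)$ whenever $x\in V_j$. If $x$ is of type A, then $d'_x$ takes the value $k-2$ in $[p^-,p^+]$, so $A_x$ or $B_x$ holds. If $x$ is of type B, then for some $j$ we have $d'_x(t_j)=k-3$ and, by \eqref{eq:layer}, $d'_x(t_{j-1})\geq k-2$. So $B_x$ holds. Thus, on each forced path of $F$, there is a set of at most $J$ inner vertices at which $A_x$ holds, and $B_x$ holds at all the others.

\smallskip
\noindent\textbf{Summing over candidates.} There are $d_x(d_x-1)$ ways to pass through $x$. Since $\Psi'(p_N)=1$, equation \eqref{eq:deriv} gives
\[
\sum_{x\in\A}d_x(d_x-1)\,\PP(A_x)=M.
\]
The event $B_x$ requires $d_x\geq3$, and then
\[\PP(B_x)\leq6K\omega\,d_x\,\PP\big(\Bin(d_x-3,p^-)\leq k-2\big).\]
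The last factor decays exponentially in $d_x$. So, for a constant $C_1$,
\[
\sum_{x\in\A}d_x(d_x-1)\,\PP(B_x)\leq C_1\omega M.
\]
Put $w_n=\sum_{i\leq\min(J,n)}\binom ni(C_1\omega)^{n-i}$, and consider the candidates whose paths have $n_1,\ldots,n_R$ inner vertices. They have $s=R+n_1+\cdots+n_R$ pairs. By \eqref{eq:present} and the independence of the labels, the probability that $\mathcal E$ holds and one of them is present and forms a net is at most
\begin{equation}\label{eq:product}
(2/M)^R\,w_{n_1}\cdots w_{n_R},
\end{equation}
apart from the contribution of the exceptional events.

The sum of $\PP(F\subseteq\mathscr C_N)$ over all partial pairings with $s$ pairs is $\binom{M/2}s$. The exceptional events of all candidates therefore contribute, in total, at most
\[
\sum_{s\leq R(L+1)}\binom{M/2}se^{-c_0N\omega^4}\leq e^{O(N\omega^5)-c_0N\omega^4}\leq N^{-3R}.
\]

\noindent\textbf{Conclusion.} First take $R=1$ and $n_1=L$. Since $J=O(\log N)$, we have $w_L\leq2^L(C_1\omega)^{L-J}=o(N^{-2})$. Summing over the at most $M^2$ frames shows that, except with probability $o(1)$, on $\mathcal E$ no forced path has exactly $L$ inner vertices. Subpaths of forced paths are forced, so the event
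\[
\mathcal E'=\mathcal E\cap\{\text{every forced path has fewer than }L\text{ inner vertices}\}
\]
satisfies $\PP(\mathcal E\setminus\mathcal E')\to0$.

On $\mathcal E'$, every net with the given frame is a candidate. Moreover
\[
\sum_{n\geq0}w_n=\sum_{i=0}^J(1-C_1\omega)^{-i-1}=O(\log N).
\]
Summing \eqref{eq:product} over $n_1,\ldots,n_R$, we see that the hypothesis of Lemma \ref{lem:count} holds for $\mathcal E'$ with $\Lambda=O(\log N)$. Since $(18\Delta^2\Lambda)^{32}=O(\omega^{-224})$, we may take $R_0=N\omega^{225}$, and the lemma follows.
\end{proof}

\end{document}
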